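\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\rege}{\operatorname{reg}_{\mathrm{even}}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Optimal packings of Hamilton cycles in every large Dirac graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rege(G)$ be the largest even $r$ for which the graph $G$ has an $r$-regular spanning subgraph. We prove that if $n$ is sufficiently large, then every graph $G$ on $n$ vertices with minimum degree at least $n/2$ contains $\rege(G)/2$ edge-disjoint Hamilton cycles. This is best possible for each such graph and confirms a conjecture of K\"uhn, Lapinskas and Osthus for large $n$. As part of the proof we show that, for some absolute constant $\alpha>0$ and all even $r\ge(1/2-\alpha)n$, a large $r$-regular graph has a Hamilton decomposition if and only if it is $r$-edge-connected. We also determine the maximum number of edge-disjoint Hamilton cycles in every large digraph of minimum semidegree at least $(1/2+\eps)n$.
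\end{abstract}
\maketitle

\section{Introduction}

A graph $G$ on $n\ge3$ vertices is a \emph{Dirac graph} if $\delta(G)\ge n/2$. Dirac~\cite{Dirac} showed that such graphs are Hamiltonian, and Nash-Williams~\cite{NW} showed that they even have $\lfloor 5n/224\rfloor$ edge-disjoint Hamilton cycles. This leads to the following question: \emph{exactly how many edge-disjoint Hamilton cycles does a given Dirac graph contain?}

The union of $m$ edge-disjoint Hamilton cycles is a $2m$-regular spanning subgraph. So the answer is at most $\rege(G)/2$, where $\rege(G)$ is the largest even $r$ such that $G$ has an $r$-regular spanning subgraph. Write $\rege(n,\delta)$ for the minimum of $\rege(G)$ over all graphs with $n$ vertices and minimum degree $\delta$. Improving an approximate result of Christofides, K\"uhn and Osthus~\cite{CKO}, K\"uhn, Lapinskas and Osthus~\cite{KLO} found $\rege(n,\delta)/2$ edge-disjoint Hamilton cycles whenever $\delta\ge(1/2+\eps)n$ and $n$ is large. Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} extended this to all $\delta\ge n/2$. They also answered the question for regular graphs.

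\begin{thm}[\cite{CKLOT}]\label{thm:old}
Let $G$ be a Dirac graph on $n$ vertices, where $n$ is sufficiently large. Then $G$ contains $\rege(n,\delta(G))/2$ edge-disjoint Hamilton cycles. If $G$ is regular of even degree, then $G$ has a Hamilton decomposition.
\end{thm}

The first bound is sharp for the worst graph of each minimum degree, but for other graphs it can be too small by a factor of about two. Indeed, $\rege(n,\lceil n/2\rceil)$ is close to $n/4$. The following conjecture from~\cite{KLO}, restated in~\cite{CKLOT}, gives the exact answer for every Dirac graph and contains both parts of Theorem~\ref{thm:old}.

\begin{conjecture}\label{conj}
Every Dirac graph $G$ contains $\rege(G)/2$ edge-disjoint Hamilton cycles.
\end{conjecture}

For large $n$, K\"uhn and Osthus~\cite{KO2} proved this when $\delta(G)\ge(2-\sqrt2+\eps)n$. Ferber, Krivelevich and Sudakov~\cite{FKS} obtained $(1-\eps)\rege(G)/2$ cycles when $\delta(G)\ge(1/2+\eps)n$. Our main result is Conjecture~\ref{conj} for all large $n$.

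\begin{thm}\label{thm:main}
There exists $n_0$ such that every graph $G$ on $n\ge n_0$ vertices with $\delta(G)\ge n/2$ contains $\rege(G)/2$ edge-disjoint Hamilton cycles.
\end{thm}

Just below degree $n/2$ a regular graph may be disconnected, so the second part of Theorem~\ref{thm:old} fails. Our second result, which is an ingredient of Theorem~\ref{thm:main}, says that small edge cuts are the only obstruction throughout a linear range of degrees.

\begin{thm}\label{thm:regular}
There exist $\alpha>0$ and $n_0$ such that the following holds for all $n\ge n_0$ and all even $r\ge(1/2-\alpha)n$. An $r$-regular graph on $n$ vertices has a Hamilton decomposition if and only if it is $r$-edge-connected.
\end{thm}

The new case of Theorem~\ref{thm:regular} is that of graphs close to two disjoint cliques. For these, the results of~\cite{CKLOT} require $r\ge n/2-1$.

A directed version of Conjecture~\ref{conj} was suggested in~\cite{CKLOT}; see~\cite{KO2} for earlier results on digraphs. For a digraph $G$, let $\reg(G)$ be the largest $r$ such that $G$ has a spanning subdigraph with all in- and outdegrees equal to $r$.

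\begin{thm}\label{thm:digraph}
For every $\eps>0$ there exists $n_0$ such that every digraph $G$ on $n\ge n_0$ vertices with all in- and outdegrees at least $(1/2+\eps)n$ contains $\reg(G)$ edge-disjoint Hamilton cycles.
\end{thm}

Like the earlier exact results, ours depend on the theorem of K\"uhn and Osthus~\cite{KO1} on Hamilton decompositions of robust expanders. So $n_0$ is very large, and we do not settle Conjecture~\ref{conj} for small $n$.

\section{Notation}

Graphs are simple unless stated otherwise. Digraphs have no loops, and at most one edge in each direction between two vertices. For a digraph $G$, we write $\delta(G)$ for the minimum of all in- and outdegrees. An \emph{$r$-factor} of a graph or digraph is a spanning subgraph in which all degrees (respectively, all in- and outdegrees) equal $r$. A \emph{fractional $r$-factor} of a graph $G$ is a function $w:E(G)\to[0,1]$ whose sum over the edges at each vertex is~$r$.

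We write $d_G(v,S)$ for the number of neighbours of $v$ in $S$, $e_G(S)$ for the number of edges inside $S$, and $e_G(S,T)$ for the number of edges between disjoint sets $S$ and $T$. For arbitrary $S,T\subseteq V(G)$, let $e'_G(S,T)$ be the number of pairs $(x,y)\in S\times T$ with $xy\in E(G)$; in a digraph, the edge must be directed from $x$ to $y$. If the edges have weights $w$, then $w(S,T)$ is the total weight of these pairs. We put $\overline S:=V(G)\setminus S$.

A \emph{fictive matching} on a set $V$ is a matching of newly created edges with ends in $V$. Its edges are distinct from all other edges under discussion, even those with the same ends. We use $+$ for unions of edge sets, so the result may be a multigraph. A sequence of fictive matchings on $V$ is \emph{$\eps$-sparse} if each has at most $\eps|V|$ edges and each vertex is covered by at most $\eps|V|$ of them.

A statement holds for $a\ll b$ if it holds whenever $a\le f(b)$, for a suitable positive non-decreasing function $f$. Longer hierarchies are read from right to left, and all constants in them are positive. We write $a=b\pm c$ for $|a-b|\le c$, and ignore rounding where it does not matter.

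\section{Tools and proof outline}

\subsection{Known results}
A digraph $G$ on $n$ vertices is a \emph{robust $(\nu,\tau)$-expander} if for every set $S$ with $\tau n\le|S|\le(1-\tau)n$, at least $|S|+\nu n$ vertices have at least $\nu n$ inneighbours in $S$. (Such digraphs are usually called robust outexpanders.) For graphs, replace inneighbours by neighbours.

\begin{thm}[K\"uhn and Osthus~\cite{KO1,KO2}]\label{thm:KO}
For every $\alpha>0$ there is $\tau>0$ such that the following holds for every $\nu>0$ and all sufficiently large $n$. Let $G$ be an $r$-regular robust $(\nu,\tau)$-expander on $n$ vertices with $r\ge\alpha n$. If $G$ is a digraph, or if $G$ is a graph and $r$ is even, then $G$ has a Hamilton decomposition.
\end{thm}

We also need approximate decompositions with prescribed edges. The next result is the special case for matchings of a theorem of Gir\~ao, Granet, K\"uhn, Lo and Osthus~\cite[Theorem~14.2]{GGKLO}.

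\begin{thm}\label{thm:approx}
Suppose $1/n\ll\tau\ll a\le1$ and $1/n\ll\eps\ll\eta,\nu\le1$. Let $D$ be a digraph on $n$ vertices which is a robust $(\nu,\tau)$-expander and has all in- and outdegrees $(a\pm\eps)n$. Let $\ell\le(a-\eta)n$, and let $M_1,\dots,M_\ell$ be an $\eps$-sparse sequence of directed fictive matchings on $V(D)$. Then $D+M_1+\dots+M_\ell$ contains edge-disjoint Hamilton cycles $C_1,\dots,C_\ell$ with $M_i\subseteq C_i$ for all $i$.
\end{thm}

A graph $G$ on $n$ vertices is \emph{$\eps$-close to $K_{n/2,n/2}$} if some set $A$ of $\lfloor n/2\rfloor$ vertices has $e(A)\le\eps n^2$. It is \emph{$\eps$-bipartite} if $A$ can be chosen so that also $e(\overline A)\le\eps n^2$. It is \emph{$\eps$-close to two cliques} if some set $A$ of $\lfloor n/2\rfloor$ vertices has $e(A,\overline A)\le\eps n^2$.

\begin{lem}[\cite{KLO}]\label{lem:tri}
Suppose $1/n\ll\kappa\ll\nu\ll\tau,\eps<1$. A graph on $n$ vertices with minimum degree at least $(1/2-\kappa)n$ is $\eps$-close to $K_{n/2,n/2}$, or $\eps$-close to two cliques, or a robust $(\nu,\tau)$-expander.
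\end{lem}

The following two statements are proved in~\cite{CKLOT}. They are Theorems~1.5 and~1.6 of~\cite{CKLOT2}.

\begin{thm}\label{thm:bip}
\mbox{}
\begin{enumerate}
\item There is $\eps_1>0$ such that, for large $n$ and even $r\ge(1/2-\eps_1)n$, every $\eps_1$-bipartite $r$-regular graph on $n$ vertices has a Hamilton decomposition.
\item Suppose $1/n\ll\eps\ll\alpha$. Let $G$ be an $\eps$-bipartite graph on $n$ vertices with $\delta(G)\ge(1/2-\eps)n$. If $G$ has an $r$-factor, where $n/100\le r\le(1/2-\alpha)n$ and $r$ is even, then $G$ contains $r/2$ edge-disjoint Hamilton cycles.
\end{enumerate}
\end{thm}

\subsection{Proof overview}
Let $G$ be a Dirac graph and $r:=\rege(G)$. An arbitrary $r$-factor of $G$ need not be connected. Also, we have no degree to spare, so we cannot begin by setting aside a sparse expanding factor as in~\cite{KLO}. Instead we optimise over all $r$-factors.

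Suppose first that $r\ge(1/2-\alpha)n$. A switching argument shows that $G$ has an $r$-edge-connected $r$-factor (Lemma~\ref{lem:conn}), so it suffices to prove Theorem~\ref{thm:regular} for graphs close to two cliques. Here we follow the plan of~\cite{CKLOT}: the edges outside the two cliques are divided into path systems, one for each Hamilton cycle, and these are represented by fictive edges. We carry out both steps differently (Lemmas~\ref{lem:systems} and~\ref{lem:prescribed}), which allows degrees below $n/2$. This is done in Section~\ref{sec:near}.

Now suppose that $r<(1/2-\alpha)n$. Then $G$ cannot be close to two cliques, and if $G$ is close to $K_{n/2,n/2}$ we can use Theorem~\ref{thm:bip}. So we may assume that $G$ is a robust expander. In Section~\ref{sec:far} we choose a fractional $r$-factor whose weight is spread out as much as possible, and use linear programming duality to show that it expands. We then round it to an $r$-factor and apply Theorem~\ref{thm:KO}. The cases are combined in Section~\ref{sec:proofs}.

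\subsection{Auxiliary lemmas}
In a graph or digraph on $n$ vertices, a \emph{$\tau$-pair} is a pair $(S,T)$ of vertex sets, not necessarily disjoint, with $|S|+|T|=n$ and $|S|,|T|\ge\tau n$.

\begin{lem}\label{lem:pairs}
Let $G$ be a graph or digraph on $n$ vertices. If $G$ is a robust $(\nu,\tau)$-expander, then $e'(S,T)\ge\nu^2n^2$ for all $\tau$-pairs. Conversely, if $e'(S,T)\ge2\nu n^2$ for all $\tau$-pairs, then $G$ is a robust $(\nu,\tau)$-expander.
\end{lem}
\begin{proof}
Let $N$ be the set of vertices with at least $\nu n$ (in)neighbours in $S$. If $|N|\ge|S|+\nu n$, then every $T$ of size $n-|S|$ has $|T\cap N|\ge\nu n$, so $e'(S,T)\ge\nu^2n^2$. Otherwise some $T$ of this size has $|T\cap N|<\nu n$, and then $e'(S,T)<2\nu n^2$.
\end{proof}

Call a graph on $n$ vertices \emph{$(\eps,p)$-dense} if $e'(S,T)\ge p|S||T|-\eps n^2$ for all vertex sets $S,T$. As in~\cite{KO2}, we pass from graphs to digraphs by a random orientation.

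\begin{lem}\label{lem:orient}
Suppose $1/n\ll\eps\ll\nu\ll\tau,p$. Every $(\eps,p)$-dense graph $H$ on $n$ vertices has an orientation which is a robust $(\nu,\tau)$-expander and satisfies $|d^+(v)-d^-(v)|\le1$ for all~$v$.
\end{lem}
\begin{proof}
Take a maximal family of edge-disjoint $4$-cycles, and orient each cyclically, choosing the directions independently at random. Only $O(n^{3/2})$ edges remain. Like any graph, they have an orientation in which all in- and outdegrees differ by at most one. By Hoeffding's inequality and a union bound, with high probability the resulting digraph $D$ has $e'_D(S,T)\ge e'_H(S,T)/2-\eps n^2$ for all $S,T$. Now apply Lemma~\ref{lem:pairs}.
\end{proof}

Combining this with Theorem~\ref{thm:approx}, with the matchings directed arbitrarily, gives the following.

\begin{cor}\label{cor:approx}
Suppose $1/n\ll\eps\ll\eta,p$ and $a\ge\eta$. Let $H$ be an $(\eps,p)$-dense graph on $n$ vertices with all degrees $(2a\pm\eps)n$. Let $\ell\le(a-\eta)n$, and let $M_1,\dots,M_\ell$ be an $\eps$-sparse sequence of fictive matchings on $V(H)$. Then $H+M_1+\dots+M_\ell$ contains edge-disjoint Hamilton cycles $C_1,\dots,C_\ell$ with $M_i\subseteq C_i$ for all $i$.
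\end{cor}

The next fact is well known.

\begin{lem}\label{lem:pairing}
If a graph $K$ has $2t\ge8$ edges and $\Delta(K)\le t$, then $E(K)$ can be partitioned into $t$ pairs of disjoint edges.
\end{lem}
\begin{proof}
At most two vertices have degree $t$, as $3t-3>2t$. So these vertices induce a forest, and $K$ has a proper edge-colouring with $t$ colours by Fournier's form~\cite{Fournier} of Vizing's theorem. By exchanging colours along alternating paths we can make all colour classes the same size.
\end{proof}

Let $X$ and $Y$ be disjoint sets. An \emph{$XY$-system} is a union $J$ of vertex-disjoint non-trivial paths, with ends in $X\cup Y$ and internal vertices outside $X\cup Y$, such that the number of paths joining $X$ to $Y$ is positive and even. The following is a version of the fictive edge construction in~\cite{CKLOT}.

\begin{lem}\label{lem:glue}
For every $XY$-system $J$ there is a fictive matching $J^X$ with vertex set $V(J)\cap X$ and the following property. For every cycle $C^X\supseteq J^X$ with vertex set $X$ there is a fictive matching $J^Y$ with vertex set $V(J)\cap Y$ such that, for every cycle $C^Y\supseteq J^Y$ with vertex set~$Y$,
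\[
(C^X-J^X)+J+(C^Y-J^Y)
\]
is a cycle with vertex set $X\cup Y\cup V(J)$.
\end{lem}
\begin{proof}
To form $J^X$, join the ends of each path which has both ends in $X$, and pair up the remaining vertices of $V(J)\cap X$ arbitrarily. There is at least one pair of the second kind. Hence $(C^X-J^X)+J$ is a union of vertex-disjoint paths covering $X\cup V(J)$, whose ends are exactly the vertices of $V(J)\cap Y$. Let $J^Y$ join the ends of each of these paths.
\end{proof}

\section{The near-extremal cases}\label{sec:near}

\subsection{Two reductions}
The case of graphs close to $K_{n/2,n/2}$ follows quickly from Theorem~\ref{thm:bip}.

\begin{lem}\label{lem:bip}
Suppose $1/n\ll\eps\ll1$. Let $G$ be a graph on $n$ vertices which is $\eps$-close to $K_{n/2,n/2}$ and has $\delta(G)\ge(1/2-\eps)n$. If $G$ has an $r$-factor $F$, where $r\ge n/100$ is even, then $G$ contains $r/2$ edge-disjoint Hamilton cycles.
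\end{lem}
\begin{proof}
Take $A$ with $|A|=\lfloor n/2\rfloor$ and $e_G(A)\le\eps n^2$. At most $3\eps n^2$ pairs in $A\times\overline A$ are non-adjacent. So the set $W$ of vertices with fewer than $(1/2-\sqrt\eps)n$ neighbours on the opposite side has size at most $7\sqrt\eps n$. Since $F$ is regular, $e_F(\overline A)\le e_F(A)+n$. Let $G'$ consist of $F$, all edges of $G$ between $A$ and $\overline A$, and all edges of $G$ meeting $W$. Then $G'$ is $8\sqrt\eps$-bipartite and $\delta(G')\ge(1/2-\sqrt\eps)n$. If $r\ge(1/2-\eps_1)n$, apply Theorem~\ref{thm:bip}(i) to $F$. Otherwise apply Theorem~\ref{thm:bip}(ii) to $G'$.
\end{proof}

An \emph{$\eps$-split} of a graph $G$ on $n$ vertices is a partition $A,B,V_0$ of $V(G)$ such that $|V_0|\le\eps n$ and, for each $Y\in\{A,B\}$ and $v\in Y$,
\[
|Y|=(1/2\pm\eps)n,\qquad d(v,Y)\ge(1/2-\eps)n,\qquad d(v,\overline Y)\le\eps n.
\]
If $1/n\ll\eps\ll1$, $\delta(G)\ge(1/2-\eps)n$ and $G$ is $\eps$-close to two cliques, then $G$ has a $4\sqrt\eps$-split. Indeed, move to $V_0$ all vertices with at least $\sqrt\eps n$ neighbours on the opposite side.

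\begin{lem}\label{lem:largefactor}
Suppose $1/n\ll\eps\ll\alpha\ll1$. If a Dirac graph $G$ on $n$ vertices has an $\eps$-split $A,B,V_0$, then $\rege(G)\ge(1/2-\alpha)n$.
\end{lem}
\begin{proof}
Let $r$ be the least even integer with $r\ge(1/2-\alpha)n$. Every $v\in V_0$ has at least $r+2$ neighbours in $A\cup B$. So we can select $r$ edges from $v$ to $A\cup B$, an even number of which go to $A$. For $x\in A$, let $t(x)$ be the number of selected edges at $x$, and put $g(x):=d(x,A)+t(x)-r$. Then $\alpha n/2\le g(x)\le2\alpha n$ and $\sum_{x\in A}g(x)$ is even.

Choose $R\subseteq G[A]$ with as many edges as possible subject to $d_R(x)\le g(x)$ for all $x\in A$. Suppose that equality does not always hold. By parity, there are vertices $u,v$ at which it fails, where either $u\ne v$, or $u=v$ and $d_R(u)\le g(u)-2$. Let $N$ be their common neighbourhood in $G[A]-E(R)$. Then $|A\setminus N|\le6\alpha n$, and $d_R(x)=g(x)$ for all $x\in N$ by maximality. Since $|N|\alpha n/2>6\alpha n\cdot2\alpha n$, some edge $xy$ of $R$ lies in $N$. Replacing it by $ux$ and $vy$ contradicts the choice of $R$.

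Thus $d_R=g$. Construct $R'\subseteq G[B]$ in the same way. The selected edges, together with $G[A]-E(R)$ and $G[B]-E(R')$, form an $r$-factor.
\end{proof}

\subsection{Finding a highly connected factor}

\begin{lem}\label{lem:conn}
Suppose $1/n\ll\alpha\ll1$, and let $r\ge(1/2-\alpha)n$ be even. If a Dirac graph $G$ on $n$ vertices has an $r$-factor, then it has an $r$-edge-connected $r$-factor.
\end{lem}
\begin{proof}
Choose $\theta$ with $\alpha\ll\theta\ll1$. For the given $n$ and $r$, let $G$ be a counterexample with as few edges as possible. Let $F$ be an $r$-factor of $G$ with the largest possible edge-connectivity $\lambda$. All cuts of $F$ are even, so $\lambda\le r-2$. Fix a partition of $V(G)$ into non-empty \emph{sides} $A,B$ with $e_F(A,B)=\lambda$. Edges between the sides are \emph{crossing}. Let $c(v)$ be the number of crossing edges of $F$ at $v$. Put $L:=G-E(F)$ and $s:=\lceil n/2\rceil-r$, so that $\delta(L)\ge s$.

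In an $r$-regular graph, a set $X$ with $1\le|X|\le r$ sends out at least $|X|(r+1-|X|)\ge r$ edges. Hence
\begin{equation}\label{eq:sides}
\text{both sides of a cut with fewer than $r$ edges have at least $r+1$ vertices.}
\end{equation}
It follows that $1\le s\le\alpha n+1$ and $|A|,|B|\le r+2s-1$. As the cut is minimum, $c(v)\le r/2$ for all $v$. Moreover,
\begin{equation}\label{eq:nonnbrs}
\text{$v$ is non-adjacent in $F$ to at most $2s-2+c(v)$ other vertices of its side.}
\end{equation}
Summing over $v$, we see that
\begin{equation}\label{eq:dense}
\text{each side contains at most $2\alpha n^2$ pairs which are non-adjacent in $F$.}
\end{equation}

A \emph{switching} is a closed trail whose edges alternate between $F$ and $L$, which has at most $n$ edges of $F$, none of them crossing, and which has at least one crossing edge of $L$. Exchanging edges along a switching gives an $r$-factor $F'$ with $e_{F'}(A,B)>\lambda$. We write $c'(v)$ for the number of crossing edges of $F'$ at $v$.

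\step{Claim 1.} \emph{For every switching, either some $v$ has $c'(v)>r/2$, or some non-crossing edge $uv$ of $F'$ has $c'(u)=c'(v)=r/2$.}

Suppose not. By the choice of $F$, there is a non-empty proper subset $X$ of $V(G)$ with $e_{F'}(X,\overline X)\le\lambda$. By \eqref{eq:dense}, one of $A\cap X$ and $A\setminus X$ has size at most $2\sqrt\alpha n$, and similarly for $B$. So by \eqref{eq:sides}, after replacing $X$ by $\overline X$ if necessary, the set $W:=X\triangle A$ has size at most $4\sqrt\alpha n$. Every non-crossing edge with exactly one end in $W$ joins $X$ to $\overline X$. If $|W|\ge3$, then $F'$ has at least $3(r/2-|W|)>\lambda$ such edges, a contradiction. If $|W|\le2$, let $q\in\{0,1\}$ be the number of non-crossing edges of $F'$ inside $W$. Then
\[
e_{F'}(X,\overline X)\ge e_{F'}(A,B)+\sum_{v\in W}(r-2c'(v))-2q\ge e_{F'}(A,B)>\lambda,
\]
again a contradiction. This proves Claim~1.

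\medskip
Suppose that $s=1$. Then $|A|=|B|=r+1$. No vertex has $c(v)=r/2$, as moving it to the other side would contradict \eqref{eq:sides}. Each side has at least three vertices $v$ with $c(v)=0$. Each of these is adjacent in $F$ to the rest of its side, and has a crossing edge $vf(v)$ in $L$. Among them we can choose $a\in A$ and $b\in B$ with $f(a)\ne b$ and $f(b)\ne a$. The switching $a\,f(a)\,b\,f(b)\,a$ contradicts Claim~1.

So $s\ge2$. Let $Z:=\{v:c(v)\ge r/2-2\}$. Since $\lambda\le r-2$, we have $|Z|\le2$, and at most one vertex has $c(v)=r/2$. We call $A_0:=A\setminus Z$ and $B_0:=B\setminus Z$ the \emph{cores}. An edge of $L$ between the cores is \emph{usable}, and its ends are \emph{active}. Claim~1 implies that
\begin{equation}\label{eq:safe}
\text{if all crossing edges of a switching are usable, then $c'(v)\ge r/2$ for some $v\notin Z$.}
\end{equation}
In particular, such a switching has more than two crossing edges.

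For any vertex $u$, let $Y_u$ be the core on the side of $u$, and let $N_u:=N_F(u)\cap Y_u$. Call $u$ \emph{flexible} if $L[Y_u]$ has a matching of $\theta n$ edges, each of which meets $N_u$.

\step{Claim 2.} \emph{If $u,v$ are flexible vertices on the same side (possibly $u=v$), then there are distinct $x,y,y',x'\in Y_u\setminus\{u,v\}$ with $ux,yy',x'v\in E(F)$ and $xy,y'x'\in E(L)$.}

Consider the $\theta^2n^2$ pairs consisting of an edge $xy$ of the matching for $u$ and an edge $x'y'$ of the matching for $v$, labelled so that $x\in N_u$ and $x'\in N_v$. For all but $O(n)$ pairs, the edges are disjoint and avoid $u,v$. By \eqref{eq:dense}, at most $4\alpha n^2$ of these pairs have $yy'\notin E(F)$. This proves Claim~2.

\step{Claim 3.} \emph{Suppose that $u\notin Z$ or $|Z|=2$. If $u$ is not flexible, then $N_u$ contains at least $n/10$ active vertices.}

Put $\sigma:=s$ if $Z=\emptyset$, and $\sigma:=s-1$ otherwise. Let $N'$ be the set of vertices in $N_u$ with at least $\sigma$ $L$-neighbours outside $Z$. For $y\notin Z$, let $c_0(y)$ be the number of $F$-neighbours of $y$ in the opposite core, and put $h:=\sum_{y\in Y_u\setminus\{u\}}c_0(y)$.

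As $u$ is not flexible, some set $K\subseteq Y_u$ of at most $2\theta n$ vertices covers all edges of $L[Y_u]$ which meet $N_u$. Each inactive vertex of $N'\setminus K$ has at least $\sigma$ $L$-neighbours in $K\setminus\{u\}$. By \eqref{eq:nonnbrs}, each $y\in K$ has at most $2s+c_0(y)$ $L$-neighbours in $Y_u$. Since $s\le2\sigma$, the number of inactive vertices in $N'$ is at most
\[
|K|+(2s|K|+h)/\sigma\le10\theta n+h/\sigma.
\]
So it suffices to show that $|N'|-h/\sigma\ge r/4$.
\begin{itemize}
\item If $Z=\emptyset$, then $N'=N_u$, $|N_u|=r-c(u)\ge r/2$, $h=\lambda-c(u)\le|N_u|$ and $\sigma\ge2$.
\item If $|Z|=1$, then $N'=N_u$ and $|N_u|\ge r-1-c_0(u)$. Also $e_F(A_0,B_0)\le r/2$, so $h\le r/2-c_0(u)$.
\item If $|Z|=2$, then $h\le e_F(A_0,B_0)\le\lambda-(r-5)\le3$. Fix $z\in Z$, taking $z=u$ if $u\in Z$. Then $z$ has at least $r/2-3$ $F$-neighbours in $Y_u$, and each of them has at least $s-1$ $L$-neighbours outside $Z$. If $u\notin Z$ then $c(u)\le5$, so by \eqref{eq:nonnbrs} all but at most $2s+4$ of them lie in $N_u$. Either way, $|N'|\ge r/2-2s-7$.
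\end{itemize}
The required inequality holds in each case, which proves Claim~3.

\step{Claim 4.} \emph{There is at most one usable edge.}

First, there is no matching of $\theta n$ usable edges. Otherwise \eqref{eq:dense} gives two of them, $ab$ and $a'b'$ with $a,a'\in A$, such that $aa',bb'\in E(F)$, contradicting \eqref{eq:safe}. So there is a set $C$ of at most $3\theta n$ vertices which covers all usable edges and contains all $v$ with $c(v)\ge n/10$.

Next, fewer than $\theta n$ vertices on each side send a usable edge to a flexible vertex. Otherwise two of them are adjacent in $F$. Joining their flexible neighbours by Claim~2 gives a switching which contradicts \eqref{eq:safe}.

Let $U$ be the set of non-flexible vertices outside $Z$. By Claim~3 and the last two paragraphs, for every $u\in U$ there are $x(u)\in N_u\setminus C$ and $g(u)\in U\cap C$ such that $x(u)g(u)$ is usable. If $U\ne\emptyset$, then $g$ has a cycle $u_1,\dots,u_t$, which lies in $C$. Consider the closed walk
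\[
u_1\,x(u_1)\,u_2\,x(u_2)\dots u_t\,x(u_t)\,u_1.
\]
Each of its edges has exactly one end in $C$, so its edges are distinct and it is a switching. Each $u_i$ gains one crossing edge, the other vertices of $C$ gain none, and each $v\notin C$ has $c'(v)\le n/10+|C|<r/2$. This contradicts \eqref{eq:safe}.

So all vertices outside $Z$ are flexible. Given two usable edges, we could now apply Claim~2 on both sides and again contradict \eqref{eq:safe}. This proves Claim~4.

\medskip
If $|Z|\le1$, then each vertex of a smallest core has at least $n/2-|Z|-((n-|Z|)/2-1)>0$ neighbours in the other core. So $e_G(A_0,B_0)\ge r\ge\lambda+2$, contrary to Claim~4. Hence $Z=\{z_1,z_2\}$ has size two and $e_G(A_0,B_0)\le4$. A vertex of $A_0$ with no neighbour in $B_0$ has degree at most $|A_0|+1$, and vice versa. It follows that $|A_0|=|B_0|=n/2-1$, and that all but at most four vertices of each core are adjacent in $G$ to both $z_1$ and $z_2$. In particular, each $z_i$ has at least $n/5$ $L$-neighbours in each core.

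Suppose that $z_1z_2\in E(F)$. By \eqref{eq:dense} there is an edge $xy$ of $F[A_0]$ with $z_1x,z_2y\in E(L)$. Replacing $z_1z_2,xy$ by $z_1x,z_2y$ gives an $r$-factor of the Dirac graph $G-z_1z_2$. This contradicts the minimality of $G$.

Thus $z_1z_2\notin E(F)$, and so $c(z_1)+c(z_2)\le r-2$. We can therefore choose two crossing edges of $L$, each joining $Z$ to a core, such that $z_i$ lies on at most $r/2-c(z_i)$ of them. By Claims~3 and~4 every vertex is flexible, so Claim~2 extends these two edges to a switching. It satisfies $c'(z_i)\le r/2$, $c'(v)<r/2$ for $v\notin Z$, and $z_1z_2\notin E(F')$. This contradicts Claim~1.
\end{proof}

\subsection{Decomposing the exceptional edges}
Given a split $A,B,V_0$, call an edge \emph{exceptional} if it lies neither inside $A$ nor inside $B$. The next lemma distributes these edges among the future Hamilton cycles.

\begin{lem}\label{lem:systems}
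Suppose $1/n\ll\eps\ll\beta\ll1$. Let $F$ be a $2m$-regular $2m$-edge-connected graph on $n$ vertices with an $\eps$-split $A,B,V_0$. Then the exceptional edges can be decomposed into $AB$-systems $J_1,\dots,J_m$ with the following properties.
\begin{enumerate}
\item Each $J_i$ contains all of $V_0$ and at most $\sqrt\eps n$ other vertices.
\item There are a partition $U_1,U_2$ of $A\cup B$ and disjoint sets $I_1,I_2\subseteq[m]$ of size at least $\beta n$ such that $V(J_i)\subseteq V_0\cup U_j$ for $i\in I_j$, and $|Y\cap U_j|=(1/2\pm\eps)|Y|$ for $Y\in\{A,B\}$ and $j=1,2$.
\end{enumerate}
\end{lem}
\begin{proof}
Note that $m=(1/4\pm\eps)n$, and put $\gamma:=1/1000$. An edge from $v\in V_0$ to $Y\in\{A,B\}$ is \emph{free} if $d(v,Y)\ge\gamma n$. All other exceptional edges are \emph{rigid}. Every vertex lies on at most $(\gamma+\eps)n$ rigid edges.

Form a graph $F^*$ from the exceptional edges by detaching each free edge from its end in $A\cup B$ and giving it a new end of degree one, called a \emph{leaf}. Let $A^*$ consist of $A$ and the leaves of edges detached from $A$, and define $B^*$ similarly. A \emph{piece} is a non-trivial path in $F^*$ with ends in $A^*\cup B^*$, internal vertices in $V_0$, and at most one rigid edge. It is \emph{rigid} if it has a rigid edge, and \emph{plain} otherwise. So a plain piece consists of two free edges at a vertex of $V_0$. A piece is \emph{crossing} if it joins $A^*$ to $B^*$. Every piece has at most two vertices which are not leaves.

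\step{Step 1: decomposing $F^*$ into pieces.}
By Menger's theorem, $F$ has $2m$ edge-disjoint paths from $A$ to $B$ with internal vertices in $V_0$. View them in $F^*$ and direct them from $A^*$ to $B^*$. The remaining edges have even degree at each vertex of $V_0$. So they decompose into cycles inside $V_0$ and trails with ends in $A^*\cup B^*$ and internal vertices in $V_0$. Direct each of these consistently, from $A^*$ to $B^*$ whenever it joins these two sets. Now every vertex of $V_0$ has in- and outdegree $m$, and at least $2m$ more edges leave $A^*$ than enter it.

At each vertex of $V_0$, pair the incoming edges with the outgoing edges so that no two rigid edges are paired. This is possible as $(\gamma+\eps)n\le m$. Following the pairs gives a decomposition of $F^*$ into pieces, at least $2m$ of which are crossing. We now forget the directions.

Among all decompositions into pieces with at least $2m$ crossing pieces, choose one with the fewest plain crossing pieces. Let $q$ be its number of crossing pieces. Then $q\equiv e_F(A,\overline A)\equiv0\pmod2$. The following hold for each $v\in V_0$.
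\begin{itemize}
\item[(a)] If $q>2m$, then $v$ lies on at most one plain crossing piece.
\item[(b)] If $v$ lies on a non-crossing rigid piece, then it lies on no plain crossing piece.
\end{itemize}
For (a), two plain crossing pieces at $v$ could be rearranged into two non-crossing ones. For (b), exchanging two free edges at $v$ would make the rigid piece crossing and the plain piece non-crossing.

\step{Step 2: colouring the pieces.}
We colour the pieces with colours from $[m]$ so that pieces of the same colour are vertex-disjoint. Represent each crossing piece by one of its edges, namely the rigid one if there is one. Two pieces are disjoint exactly when their representatives are. Each vertex of $V_0$ lies on exactly $m$ pieces, and each other vertex on at most $\eps n$. So by Lemma~\ref{lem:pairing} the crossing pieces can be grouped into $q/2$ pairs of disjoint pieces. Give $m$ of these pairs the colours $1,\dots,m$.

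Call each remaining pair, and each non-crossing rigid piece, an \emph{item}. There are at most $2\eps n^2$ items. We colour them one at a time, using only colours $i\le m/2$ and using no colour on more than $100\eps n$ items. By (a) and (b), each vertex of an item lies on at most $2\gamma n$ pieces which are rigid or crossing. So at most $8\gamma n+n/50<\lfloor m/2\rfloor$ colours are unavailable at each step, and the colouring succeeds.

Finally, each $v\in V_0$ lies on exactly $m$ pieces, so we can give the plain non-crossing pieces at $v$ the colours still missing at $v$, one each. Every colour class now covers $V_0$ and has a positive even number of crossing pieces. It has at most $201\eps n+2$ pieces, and so at most $\sqrt\eps n$ ends.

\step{Step 3: reattaching the free edges.}
Put each vertex of $A\cup B$ into $U_1$ or $U_2$ independently and uniformly at random. A colour class $i>m/2$ has at most four vertices in $A\cup B$, and each vertex of $A\cup B$ is in at most $\eps n$ classes. So the number of classes $i>m/2$ whose vertices in $A\cup B$ all lie in $U_j$ has mean at least $m/32$ and variance at most $5\eps nm$. By the inequalities of Chebyshev and Hoeffding, we can fix $U_1,U_2$ so that both these numbers are at least $m/64$, the size condition in (ii) holds, and $d(v,Y\cap U_j)\ge\gamma n/3$ whenever $Y\in\{A,B\}$ and $d(v,Y)\ge\gamma n$. For $j=1,2$, let $I_j$ be a set of $k:=\lceil\beta n\rceil$ such colours, with $I_1\cap I_2=\emptyset$.

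Consider in turn each $v\in V_0$ and $Y\in\{A,B\}$ with $d(v,Y)\ge\gamma n$. We identify the leaves in $Y^*$ adjacent to $v$ bijectively with the vertices of $N_F(v)\cap Y$. We require that no vertex of $Y$ receives two edges of the same colour, and that leaves with a colour in $I_j$ go to $U_j$. The first requirement forbids at most $\sqrt\eps n$ vertices for each leaf, and at most $2\eps n$ leaves for each vertex. So the at most $4k$ leaves with colours in $I_1\cup I_2$ can be placed greedily. At least $\gamma n/2$ leaves remain. Each is allowed at more than half of the remaining vertices, and vice versa, so Hall's theorem completes the bijection.

This gives a colouring of the exceptional edges of $F$, whose colour classes are the required systems.
\end{proof}

\subsection{Hamilton decompositions with prescribed matchings}
In the next proof we reserve an expander, decompose the rest approximately, cover the unwanted leftover edges and finish with Theorem~\ref{thm:KO}. This general scheme appears, for example, in~\cite{GGKLO,Pf}. The difficulty here is that Theorem~\ref{thm:KO} gives no control over which edges lie in the same cycle. To overcome this, we represent each of the last prescribed matchings by a single edge directed out of a fixed vertex. Every directed Hamilton cycle then uses exactly one of these edges.

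\begin{lem}\label{lem:prescribed}
Suppose $1/n\ll\eps\ll\beta\ll1$. Let $H$ be a graph on $n$ vertices with $\delta(H)\ge(1-\eps)n$, and let $V_1,V_2$ be a partition of $V(H)$ with $|V_j|=(1/2\pm\eps)n$. Let $M_1,\dots,M_m$ be an $\eps$-sparse sequence of fictive matchings on $V(H)$ such that $H^+:=H+M_1+\dots+M_m$ is $2m$-regular. Suppose that $I_1,I_2\subseteq[m]$ are disjoint sets of size at least $\beta n$ with $V(M_i)\subseteq V_j$ for $i\in I_j$. Then $H^+$ has a decomposition into Hamilton cycles $C_1,\dots,C_m$ with $M_i\subseteq C_i$ for all $i$.
\end{lem}
\begin{proof}
Choose constants with $\eps\ll\eta\ll\nu\ll\tau\ll\beta$. Note that $2m=(1\pm\eps)n$. We may assume that $|I_1|=|I_2|=k:=\lfloor\beta n\rfloor$. Choose a set $I_0$ of $k$ further indices, and let $I_*$ consist of the other $m-3k$. Call an edge \emph{crossing} if it joins $V_1$ to $V_2$.

\step{Step 1: reserving edges.}
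Fix $z_1\in V_1$, $z_2\in V_2$, and a matching $M$ of $\lfloor n/3\rfloor$ crossing edges of $H$ which avoids $z_1,z_2$. Make the following choices greedily, using each edge of $M$ at most once.
\begin{itemize}
\item For $j=1,2$ and $i\in I_j$, choose a neighbour $x_i\in V_j\setminus(V(M_i)\cup\{z_j\})$ of $z_{3-j}$, so that the $x_i$ are distinct. Also choose $y_ia_i\in M$ with $y_i\in V_j\setminus(V(M_i)\cup\{x_i\})$.
\item For $i\in I_0$, add one or two edges of $M$ to $M_i$ to obtain a matching $J_i$ with a positive even number of crossing edges.
\end{itemize}
Independently put each edge of $H[V_j]$ into a graph $\Gamma_j$ with probability $9\beta$, into a graph $\Gamma'_j$ with probability $3\beta-2\eta$, and into neither otherwise. Both graphs have vertex set $V_j$. Obtain $H_0$ from $H$ by deleting the edges of these four graphs, the matching $M$, and all edges $z_{3-j}x_i$ with $i\in I_j$. To compensate for the last deletion, move $k$ edges at $z_j$ from $\Gamma'_j$ to $H_0$, for $j=1,2$. By Hoeffding's inequality we may assume that this is possible, and that
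\begin{itemize}
\item all degrees in $H_0$ are $(1-6\beta+\eta\pm4\eps)n$, and all degrees in $\Gamma_j$ are $(9\beta/2\pm\eps)n$;
\item $H_0$, $\Gamma_j$ and $\Gamma'_j$ are $(\eps,\beta)$-dense;
\item any two vertices of $V_j\setminus\{z_j\}$ have at least $\beta^2n$ common neighbours in $\Gamma'_j$.
\end{itemize}

\step{Step 2: the approximate decomposition.}
We have $m-3k\le((1-6\beta+\eta)/2-\eta/3)n$. So Corollary~\ref{cor:approx}, applied to $H_0$, gives edge-disjoint Hamilton cycles $C_i\supseteq M_i$ for $i\in I_*$. At each vertex they use at least $2(m-3k)-\eps n$ edges of $H_0$, leaving at most $(\eta+6\eps)n$.

\step{Step 3: covering the crossing edges.}
Let $\Lambda$ consist of the crossing edges of $H$ which lie in no $C_i$ with $i\in I_*$, lie in no $J_i$, and are not among the $4k$ edges $z_{3-j}x_i$ and $y_ia_i$. Then $\Delta(\Lambda)\le2\eta n$ and $e(\Lambda)\ge e(M)-4k\ge n/4$. Also $e(\Lambda)$ is even, since $H^+$, each $C_i$ and each $J_i$ has an even number of crossing edges.

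By Lemma~\ref{lem:pairing}, we can split $\Lambda$ into pairs of disjoint edges. Add these pairs one at a time to the $J_i$, so that each $J_i$ remains a matching and receives at most $\sqrt\eta n$ pairs. This is possible because each vertex is covered by at most $3\eta n$ of the $J_i$, so at most $12\eta n+\sqrt\eta n<k$ indices are unavailable at each step. Each $J_i$ is still a $V_1V_2$-system.

Apply Corollary~\ref{cor:approx} to $\Gamma_1$ and the following $2k$ fictive matchings: the matchings $J_i^{V_1}$ from Lemma~\ref{lem:glue} for $i\in I_0$, and $M_i+x_iy_i$ for $i\in I_1$. Here $10\sqrt\eta$, $\beta/3$, $\beta$ and $9\beta/2$ play the roles of $\eps$, $\eta$, $p$ and $a$; note that $2k\le4.1\beta|V_1|$. The resulting cycles determine matchings $J_i^{V_2}$ for $i\in I_0$. Apply Corollary~\ref{cor:approx} in the same way to $\Gamma_2$, with these matchings and with $M_i+x_iy_i$ for $i\in I_2$.

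For $i\in I_0$, Lemma~\ref{lem:glue} now gives a Hamilton cycle $C_i\supseteq J_i\supseteq M_i$ of $H^+$. For $i\in I_j$ with $j=1,2$, take the cycle found on $V_j$, delete the fictive edge $x_iy_i$, and add $z_{3-j}x_i$ and $y_ia_i$. This gives a path $Q_i\supseteq M_i$ from $z_{3-j}$ to $a_i$ whose set of internal vertices is $V_j$. All cycles $C_i$ and paths $Q_i$ constructed so far are edge-disjoint. Together they cover every crossing edge and every $M_i$.

\step{Step 4: completing the decomposition.}
Fix $j\in\{1,2\}$, and let $R\supseteq\Gamma'_j$ be the graph of unused edges inside $V_j$. Add a fictive edge $z_ja_i$ for each $i\in I_{3-j}$. The resulting multigraph $R^+$ is regular of degree $2m-2(m-2k)-2k=2k$. In particular, $z_j$ has exactly $k$ neighbours in $R$. Label them $b_i$ for $i\in I_{3-j}$.

Whenever $a_i\ne b_i$, choose a path $a_ic_ib_i$ in $\Gamma'_j-z_j$, so that these paths are edge-disjoint. This can be done greedily: if no vertex serves as $c_i$ more than $\sqrt n$ times, then only $O(\sqrt n)$ common neighbours are excluded at each step. Orient each cycle $z_ja_ic_ib_iz_j$, or $z_ja_iz_j$ if $a_i=b_i$, in this order, starting with its fictive edge. The remaining edges of $R$ form a $(2\eps,\beta)$-dense graph with even degrees, which we orient by Lemma~\ref{lem:orient}.

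The $a_i$ are distinct, and the edges leaving $z_j$ are exactly the fictive ones. So this orientation of $R^+$ has no parallel edges in the same direction. It is a $k$-regular robust $(\nu,\tau)$-expander, and so has a Hamilton decomposition by Theorem~\ref{thm:KO}. Each cycle of the decomposition contains exactly one fictive edge $z_ja_i$. Replacing this edge by $Q_i$ gives a Hamilton cycle $C_i\supseteq M_i$ of $H^+$. Doing this for $j=1,2$ completes the proof.
\end{proof}

\begin{lem}\label{lem:twocliques}
Suppose $1/n\ll\eps\ll1$. Every $2m$-regular $2m$-edge-connected graph $F$ on $n$ vertices with an $\eps$-split $A,B,V_0$ has a Hamilton decomposition.
\end{lem}
\begin{proof}
Choose $\beta$ with $\eps\ll\beta\ll1$ and apply Lemma~\ref{lem:systems}. Let $J_i^A$ be the matchings given by Lemma~\ref{lem:glue}. Each $v\in A$ is covered by exactly $d_F(v,\overline A)\le\eps n$ of them, so $F[A]+J_1^A+\dots+J_m^A$ is $2m$-regular. Apply Lemma~\ref{lem:prescribed} with the partition $A\cap U_1,A\cap U_2$ and with $2\sqrt\eps$ in place of $\eps$. This decomposes the multigraph into Hamilton cycles $C_i^A\supseteq J_i^A$. These determine matchings $J_i^B$, and in the same way we decompose $F[B]+J_1^B+\dots+J_m^B$ into Hamilton cycles $C_i^B\supseteq J_i^B$. By Lemma~\ref{lem:glue}, the graphs $(C_i^A-J_i^A)+J_i+(C_i^B-J_i^B)$ form a Hamilton decomposition of $F$.
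\end{proof}

\section{The non-extremal case}\label{sec:far}

In this section we show that robust expansion can be passed from $G$ to an $r$-factor with no loss in~$r$. For a digraph $G$, let $B(G)$ be the bipartite graph whose classes $X,Y$ are copies of $V(G)$, in which $x\in X$ is joined to $y\in Y$ if $xy\in E(G)$. Then $r$-factors of $G$ correspond to $r$-factors of $B(G)$. We regard a $\tau$-pair $(S,T)$ of $G$ as a pair of sets $S\subseteq X$ and $T\subseteq Y$.

We begin with the fractional problem. The idea of spreading out weight by maximising a concave function is familiar from the entropy method of Cuckler and Kahn~\cite{CK}. Here a piecewise linear function is more convenient.

\begin{lem}\label{lem:fractional}
Suppose $\rho\ll\alpha,\tau,\mu$. Let $G$ be a digraph on $n$ vertices with $\delta(G)\ge n/2$ such that $e'(S,T)\ge\mu n^2$ for all $\tau$-pairs. Suppose that $G$ has an $r$-factor, where $\alpha n\le r\le\delta(G)-\alpha n$. Then $B(G)$ has a fractional $r$-factor $w$ with $w(S,T)\ge\rho^2n^2$ for all $\tau$-pairs of $G$.
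\end{lem}
\begin{proof}
Choose a fractional $r$-factor $w$ of $B(G)$ which maximises $\sum_e\min\{w(e),\rho\}$. This is a linear programme, so the degree constraints have Lagrange multipliers. That is, there is a function $p:X\cup Y\to\mathbb R$ such that $w$ maximises
\[
\sum_{xy}\Big(\min\{w(xy),\rho\}+(p(x)-p(y))w(xy)\Big)
\]
over all functions from $E(B(G))$ to $[0,1]$. (Here and below $x\in X$ and $y\in Y$.) Each summand is maximised separately, so for every edge $xy$:
\begin{itemize}
\item[(P1)] if $p(x)>p(y)$, then $w(xy)=1$;
\item[(P2)] if $p(x)\ge p(y)$, then $w(xy)\ge\rho$;
\item[(P3)] if $p(x)<p(y)$, then $w(xy)\le\rho$.
\end{itemize}
If $p$ is constant, we are done by (P2). So assume that it is not.

Suppose that some $\tau$-pair $(X_1,Y_2)$ has $w(X_1,Y_2)<\rho^2n^2$. Put $X_2:=X\setminus X_1$ and $Y_1:=Y\setminus Y_2$. Then $|X_i|=|Y_i|\ge\tau n$ for $i=1,2$. As every vertex has weight $r$,
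\begin{equation}\label{eq:cut}
w(X_2,Y_1)=w(X_1,Y_2)<\rho^2n^2.
\end{equation}
Hence $r|X_i|\le|X_i||Y_i|+\rho^2n^2$, which gives
\begin{equation}\label{eq:size}
|Y_i|\ge r-\rho n\qquad\text{for }i=1,2.
\end{equation}

Let $X^+\subseteq X$ and $Y^+\subseteq Y$ be the sets on which $p$ attains its maximum over $X\cup Y$. Every vertex lies on an edge of weight more than $\rho$ and on an edge of weight less than $1$. So (P3) and (P1) show that $X^+$ and $Y^+$ are both non-empty. Applying (P3) at a vertex of $Y^+$ gives $|X^+|\ge r-\rho n$. So we can choose $i$ such that $S:=X^+\cap X_i$ has size at least $\alpha n/3$. Put $T:=Y^+\cap Y_i$ and
\[
a:=|T|/n,\qquad b:=|S|/n,\qquad d:=r/n,\qquad\delta:=\delta(G)/n.
\]

By (P3) and \eqref{eq:cut}, $w(S,T)\ge r|T|-2\rho n^2$. By (P2) and \eqref{eq:cut},
\begin{equation}\label{eq:few}
e(S,Y_{3-i})\le\rho n^2.
\end{equation}
Thus at least $|S|(\delta n-|T|)-\rho n^2$ edges join $S$ to $Y_i\setminus T$, and by (P1) they all have weight $1$. Adding up the weight at $S$, we obtain
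\[
db\ge da+b\max\{\delta-a,0\}-3\rho.
\]
This implies both $a\le b+3\rho/\alpha$ and $a(b-d)\ge b(\delta-d)-3\rho>0$. So $b>d\ge\alpha$, and
\[
a(1-d/b)\ge\delta-d-3\rho/\alpha.
\]
The left-hand side is at most $b-d+3\rho/\alpha$. It is also at most $a(1-d)\le a/(1+d)$. Since $d(\delta-d)\ge\alpha^2$, it follows that
\begin{equation}\label{eq:top}
b\ge\delta-\sqrt\rho\qquad\text{and}\qquad a\ge\delta-d+\alpha^2-\sqrt\rho.
\end{equation}

Properties (P1)--(P3) are preserved if we interchange $X$ and $Y$ and replace $p$ by $-p$. So by the first part of \eqref{eq:top}, some $Y_j$ contains at least $(\delta-\sqrt\rho)n$ vertices at which $p$ attains its minimum. None of them lies in $T$, as $p$ is not constant. If $j=i$, then
\[
|Y_i|\ge(2\delta-d+\alpha^2-2\sqrt\rho)n>n-r+\rho n,
\]
which contradicts \eqref{eq:size} for $Y_{3-i}$. So $j=3-i$. But then $|X_i|=n-|Y_j|\le(1/2+\sqrt\rho)n$, and so $|X_i\setminus S|\le2\sqrt\rho n$. By \eqref{eq:few}, the $\tau$-pair $(X_i,Y_j)$ spans at most $(2\sqrt\rho+\rho)n^2<\mu n^2$ edges, a contradiction.
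\end{proof}

A graph with a fractional $r$-factor need not have an $r$-factor. However, if it has one $r$-factor, then every fractional $r$-factor can be approximated by an $r$-factor. The count at the end of the proof is similar to one used for Eulerian digraphs in~\cite{HMSSY}.

\begin{lem}\label{lem:round}
Suppose $1/n\ll\xi$. Let $G$ be a graph on $n$ vertices which has an $r$-factor, and let $w$ be a fractional $r$-factor of $G$. Then $G$ has an $r$-factor $F$ with $e'_F(S,T)\ge w(S,T)-\xi n^2$ for all $S,T\subseteq V(G)$.
\end{lem}
\begin{proof}
Keep each edge $e$ independently with probability $w(e)$. By Hoeffding's inequality, this yields a spanning subgraph $R$ with all degrees $r\pm n^{2/3}$ and with $e'_R(S,T)\ge w(S,T)-\xi n^2/2$ for all $S,T$. Choose an $r$-factor $F$ of $G$ for which $|E(F)\triangle E(R)|$ is smallest. It suffices to show that this number is at most $\xi n^2/4$, so suppose that it is larger.

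Colour $E(F)\setminus E(R)$ red and $E(R)\setminus E(F)$ blue. By the choice of $F$, no cycle alternates between red and blue. At each vertex, the red and blue degrees differ by at most $n^{2/3}$. By considering a random partition, we find a partition $X,Y$ of $V(G)$ such that at least $\xi n^2/10$ coloured edges join $X$ to $Y$, and among these edges the red and blue degrees at each vertex differ by at most $3n^{2/3}$. Direct the red ones from $X$ to $Y$ and the blue ones from $Y$ to $X$.

The resulting digraph $D$ is acyclic. Label its vertices $1,\dots,n$ so that $u<v$ for all $uv\in E(D)$. At most $\xi n^2/20$ edges have $v-u\le\xi n/20$. Therefore
\[
\frac{\xi^2n^3}{400}\le\sum_{uv\in E(D)}(v-u)=\sum_{v=1}^n v\,\big(d_D^-(v)-d_D^+(v)\big)\le3n^{8/3},
\]
a contradiction.
\end{proof}

\begin{lem}\label{lem:expander}
Suppose $1/n\ll\nu'\ll\nu,\tau,\alpha$. Let $G$ be a graph or digraph on $n$ vertices which is a robust $(\nu,\tau)$-expander with $\delta(G)\ge n/2$. If $G$ has an $r$-factor, where $\alpha n\le r\le\delta(G)-\alpha n$, then $G$ has an $r$-factor which is a robust $(\nu',\tau)$-expander.
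\end{lem}
\begin{proof}
Choose $\rho$ with $\nu'\ll\rho\ll\nu,\tau,\alpha$. If $G$ is a digraph, apply Lemma~\ref{lem:fractional} with $\mu:=\nu^2$, as we may by Lemma~\ref{lem:pairs}. Then apply Lemma~\ref{lem:round} to $B(G)$ with $\xi:=\rho^2/8$.

If $G$ is a graph, apply Lemma~\ref{lem:fractional} to the digraph obtained by replacing each edge with two opposite edges. Give each edge of $G$ the average of its two weights. This is a fractional $r$-factor $w$ of $G$. Since $(T,S)$ is a $\tau$-pair whenever $(S,T)$ is, we still have $w(S,T)\ge\rho^2n^2$ for all $\tau$-pairs. Apply Lemma~\ref{lem:round} to $G$ with the same $\xi$.

In both cases we obtain an $r$-factor $F$ of $G$ with $e'_F(S,T)\ge\rho^2n^2/2$ for all $\tau$-pairs. The result follows from Lemma~\ref{lem:pairs}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:regular} and~\ref{thm:digraph}}\label{sec:proofs}

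\begin{proof}[Proof of Theorem~\ref{thm:regular}]
A Hamilton cycle has at least two edges in every cut, so $r$-edge-connectivity is necessary. For the converse, choose $1/n_0\ll\alpha\ll\nu\ll\tau,\eps\ll1$. Let $F$ be an $r$-regular $r$-edge-connected graph as in the theorem, and apply Lemma~\ref{lem:tri}. If $F$ is a robust $(\nu,\tau)$-expander, use Theorem~\ref{thm:KO}. If $F$ is $\eps$-close to $K_{n/2,n/2}$, use Lemma~\ref{lem:bip}. Otherwise $F$ has a $4\sqrt\eps$-split, and we use Lemma~\ref{lem:twocliques}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $1/n_0\ll\nu'\ll\nu\ll\tau,\eps\ll\alpha\ll1$, and let $r:=\rege(G)$. If $r\ge(1/2-\alpha)n$, then $G$ has an $r$-edge-connected $r$-factor by Lemma~\ref{lem:conn}. By Theorem~\ref{thm:regular}, this factor decomposes into $r/2$ Hamilton cycles.

So assume that $r<(1/2-\alpha)n$. By the theorem of Nash-Williams~\cite{NW}, $r\ge2\lfloor5n/224\rfloor\ge n/25$. By Lemma~\ref{lem:largefactor}, $G$ has no $4\sqrt\eps$-split, so it is not $\eps$-close to two cliques. If $G$ is $\eps$-close to $K_{n/2,n/2}$, we are done by Lemma~\ref{lem:bip}. So by Lemma~\ref{lem:tri} we may assume that $G$ is a robust $(\nu,\tau)$-expander. Then Lemma~\ref{lem:expander} gives an $r$-factor which is a robust $(\nu',\tau)$-expander, and Theorem~\ref{thm:KO} decomposes it into $r/2$ Hamilton cycles.
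\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:digraph}]
Choose $1/n_0\ll\nu'\ll\nu\ll\tau\ll\eps$, and let $r:=\reg(G)$. By Hall's theorem we can remove perfect matchings from $B(G)$ as long as its minimum degree is at least $n/2$. So $r\ge\eps n$.

One set in every $\tau$-pair has size at least $n/2$. Hence every digraph $D$ on $n$ vertices with $\delta(D)\ge(1+\eps)n/2$ satisfies $e'_D(S,T)\ge\eps\tau n^2/2$ for all $\tau$-pairs, and so is a robust $(\nu,\tau)$-expander. If $r\ge(1+\eps)n/2$, this applies to any $r$-factor of $G$. Otherwise it applies to $G$, and Lemma~\ref{lem:expander} with $\alpha:=\eps/2$ gives an $r$-factor which is a robust $(\nu',\tau)$-expander. In either case, Theorem~\ref{thm:KO} yields $r$ edge-disjoint Hamilton cycles.
\end{proof}

\end{document}
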